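# Nonpositively curved homology spheres, and a Kan–Thurston theorem for closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed aspherical manifolds with the integral homology of $S^n$ for every $n\not\equiv2\pmod 4$. They carry Riemannian metrics with nonpositive curvature operator, and no homology sphere of dimension $n\equiv 2\pmod 4$ carries such a metric. We also show that, for every closed connected PL manifold $X$, some closed aspherical manifold maps to $X\times S^1$ by a homology equivalence.

## 1. Introduction

Kan and Thurston [KT] proved that every connected space has the homology of an aspherical space. For closed manifolds, the first case of the corresponding problem is:

> In which dimensions is there a closed aspherical manifold with the integral homology of a sphere?

**Previous results.** Dimension 3 is classical. Dimension 4 is Problem 4.17 on Kirby's list. Luo [Lu] constructed aspherical rational homology 4-spheres, and Ratcliffe and Tschantz [RT] solved the problem by constructing infinitely many integral ones.

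In higher dimensions, Szczepański [Sz] found flat *rational* homology spheres in all odd dimensions, and Hillman [Hi] constructed closed aspherical 5-manifolds with $H_1=0$. To my knowledge, no aspherical integral homology sphere was known in any dimension $n\ge5$.

For a general closed oriented PL manifold $X$, hyperbolization [G2, DJ] gives a closed aspherical manifold mapping to $X$. The map is surjective on homology, but in general not injective.

**New results.**

**Theorem A.** *Let $n\geq1$. There is a closed smooth Riemannian $n$-manifold with nonpositive curvature operator and with the integral homology of $S^n$ if and only if $n\not\equiv2\pmod4$. For each such $n\ge3$ there are infinitely many, with pairwise nonisomorphic fundamental groups.*

These manifolds have nonpositive sectional curvature, so they are aspherical. An aspherical homology sphere of dimension $n\equiv2\pmod4$ would contradict the open Hopf–Thurston conjecture $(-1)^{n/2}\chi\ge0$ (see [BFR] for its status). Theorem A therefore gives examples in every dimension that this conjecture allows.

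**Theorem B.** *Let $X$ be a closed connected PL manifold of dimension $n\ge1$. There are a closed aspherical topological $(n+1)$-manifold $N$ and a map $N\to X\times S^1$ that induces an isomorphism on integral homology. It is also an isomorphism on homology with any local coefficients pulled back from $X$.*

The circle cannot be omitted in general, as $X=S^2$ shows.

**The method.** The method has some resemblance to the work of Park, Park and Park [PPP] on real toric manifolds. They modify a cube along faces and study a manifold glued from copies of the result. By the Suciu–Trevisan formula [ST], its rational homology is a sum of terms indexed by subsets, that is, by sign characters. They show that each term depends only on the data induced on its subset, is multiplicative, and vanishes as soon as one factor is acyclic.

We modify corners so that *every* term indexed by a nonempty subset vanishes. Sign characters leave 2-torsion behind, since the cyclotomic polynomial $\Phi_2$ has $\Phi_2(1)=2$. We use characters of pairwise coprime orders $m_i$ that are not prime powers. The term for a subset $I$ then has order $m_I=\prod_{i\in I}m_i$, and it disappears integrally in a mapping torus because $\Phi_{m_I}(1)=1$. Lemma 2.2 is this mechanism, and Lemma 6.1 is its iteration on the cube. No theorem of [PPP] is needed in the proofs.

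The identity $\Phi_m(1)=1$ is used as in Brieskorn's homology spheres [Br]. Gluing along product collars follows the construction of nonpositively curved graph manifolds [G1, Le]. Lemma 4.2 is a twisted form of knot surgery [FS], and the gluing in Section 6 is the usual one in hyperbolization [DJ].

## 2. The vanishing lemma

Homology is integral unless stated otherwise. The mapping torus of a homeomorphism $\psi$ of $S$ is
$$M(\psi)=(S\times\mathbb R)/\big((x,t)\sim(\psi x,t+1)\big).$$
The action of $\psi$ makes $H_*(S)$ a $\mathbb Z[z^{\pm1}]$-module. Tensor products are over $\mathbb Z$, with the diagonal action.

For an equivariant map $g$, let $H_*(g)$ be the homology of its mapping cylinder relative to its source. The relative Wang sequence gives:

**(W)** If $z-1$ is bijective on $H_*(g)$, then $g$ induces a homology equivalence of mapping tori.

Let $D$ be a set of positive integers. A module has *type $D$* if it is annihilated by a product of cyclotomic polynomials $\Phi_d$ with $d\in D$, repetitions allowed. Equivalently, it has a finite filtration in which each quotient is annihilated by one such $\Phi_d$. This property passes to submodules, quotients and extensions.

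**Lemma 2.1.**

(a) *If $A$ and $A'$ have types $D$ and $D'$, and all $d\in D$ are coprime to all $d'\in D'$, then $A\otimes A'$ has type $DD'=\{dd'\}$.*

(b) *If every $d\in D$ has at least two distinct prime factors, then $z-1$ is bijective on every module of type $D$.*

*Proof.* (a) By right exactness we may assume that $\Phi_d$ annihilates $A$ and $\Phi_{d'}$ annihilates $A'$. Then $A\otimes A'$ is a module over $\mathbb Z[\zeta_d]\otimes\mathbb Z[\zeta_{d'}]=\mathbb Z[\zeta_{dd'}]$. On it $z$ acts as $\zeta_d\zeta_{d'}$, a primitive root of unity of order $dd'$.

(b) Here $\Phi_d(1)=1$, so the module is annihilated by a polynomial congruent to $1$ modulo $z-1$. ∎

From now on, $m=p_1\cdots p_r$ is a product of $r\ge2$ distinct primes, and $C(m)$ is the set of its composite divisors. An *$m$-surface* is a pair $(\Theta,\tau)$ such that:

- $\Theta$ is a compact connected oriented surface with one boundary circle and $\chi(\Theta)<0$;
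- $\tau$ is a homeomorphism of $\Theta$ that is the identity near the boundary;
- $H_1(\Theta)$ has type $C(m)$.

Lemma 4.1 constructs one for each $m$. Collapsing the complement of a thin boundary collar gives a map $\kappa:\Theta\to D^2$ with $\kappa\tau=\kappa$.

**Lemma 2.2 (vanishing).** *Let $(\Theta,\tau)$ be an $m$-surface. Let $\psi$ be a homeomorphism of a compact manifold $S$ such that $H_*(S)$ has type $D$, where every $d\in D$ is coprime to $m$. Then the relative homology of $1\times\kappa:S\times\Theta\to S\times D^2$ has type $D\,C(m)$. The induced map*
$$M(\psi\times\tau)\longrightarrow M(\psi)\times D^2$$
*is a homology equivalence.*

*Proof.* The module $H_*(\kappa)$ is the free abelian group $H_1(\Theta)$, placed in degree 2. By the Künneth formula,
$$H_*(1\times\kappa)=H_{*-2}(S)\otimes H_1(\Theta).$$
Apply Lemma 2.1 and (W). ∎

## 3. Blocks

A *block* is a compact Riemannian manifold with corners that is locally isometric to a product of lines, half-lines, and smooth boundaryless surfaces of curvature $\le0$. Its curvature operator is nonpositive.

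A *facet* is a face of codimension one, and a *corner* is a face of codimension two. All faces below are embedded. A face $R$ of codimension $k$ is itself a block, and has a neighbourhood isometric to $R\times[0,\epsilon]^k$ for small $\epsilon$.

Products of blocks are blocks. Gluing blocks by an isometry of facets also gives a block, because the seam $A$ has a neighbourhood $A\times[-\epsilon,\epsilon]$. We write $S^1_u$ for the circle of length $u$.

### Two-dimensional blocks

**(S1)** Take a compact hyperbolic surface with geodesic boundary. Near the boundary its metric is $dr^2+\cosh^2(r)\,ds^2$. In a thin collar, replace $\cosh r$ by a smooth convex function equal to $1$ near $r=0$. This gives a block with the same boundary lengths, and it can be done equivariantly. In particular, a pair of pants has a block metric with any three prescribed boundary lengths.

**(S2)** Take a surface tiled by equal squares, with at least four squares at each interior vertex and at most two at each boundary vertex. At a cone point the metric is $dr^2+(cr)^2d\vartheta^2$ with $c>1$. Replace $cr$ by a convex smoothing of $\max(cr,r+\delta)$ on $r\ge-\delta$, for small $\delta>0$. This gives a block.

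We use (S2) to define three blocks. For $k=5,6$, let $Q_k$ consist of $k$ squares around a vertex. It is a right-angled $k$-gon with equal sides.

For the third, start with a cylinder made of three squares, and attach a square to each of its three top edges. Fill each of the three gaps between the new squares with one more square, glued along two adjacent sides. Each interior vertex now lies in five squares. The result $Q_3^\circ$ is a right-angled triangle with a hole. Its three sides and the boundary of its hole all have the same length.

We scale these blocks so that their sides have length $\epsilon$.

### Three moves

Let $R$ be a corner of a block, with neighbourhood $R\times[0,2\epsilon]^2$. To *insert $Q$ at $R$* means to remove $R\times[0,\epsilon)^2$ and glue in $R\times Q$ along two adjacent sides of $Q$, each of length $\epsilon$. In the two-dimensional factor, the metric is flat along the seam. The angles add up to $2\pi$ at the middle of the seam and to $\pi$ at its ends. So the result is a block.

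- **Truncation.** Insert $Q_5$. This preserves the homeomorphism type and replaces $R$ by a new facet $R\times[0,\epsilon]$.
- **Drilling.** For closed $R$, insert $Q_3^\circ$. The corner disappears, and a new boundary component $R\times S^1_\epsilon$ appears. Filling it with $R\times D^2$ restores the original homeomorphism type.
- **Bending.** Let $R$ instead be a closed hypersurface in a facet, with neighbourhood $R\times[-\epsilon,2\epsilon]\times[0,2\epsilon]$. Replace $R\times[0,\epsilon]^2$ by $R\times Q_6$, glued along three consecutive sides. By the same angle count, the result is a block. It has the same homeomorphism type, and a strip around $R$ has become a new facet $R\times[0,\epsilon]$.

Call a closed block $Z$ *fillable* if, for all sufficiently small $\epsilon>0$, there are

- a block $V$ without corners whose boundary is isometric to $Z\times S^1_\epsilon$, and
- a homology equivalence $V\to Z\times D^2$ that is the identity on the boundary.

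Disjoint unions of fillable blocks are fillable. If $Z$ is fillable and $Z'$ is any closed block, then $Z'\times Z$ is fillable, using $Z'\times V$.

**Lemma 3.1 (rounding).** *Let $B$ be a connected block whose corners are all closed and fillable. Then there are a block $B'$ without corners and a homology equivalence $B'\to B$ that is surjective on $\pi_1$. The boundary $\partial B'$ is obtained from $\partial B$, with its intrinsic metric, by shortening product neighbourhoods of the corners.*

*Proof.* Drill every corner $R$. Glue a filling $V$ to each new boundary component $R\times S^1_\epsilon$, and call the result $B'$. Gluing in $R\times D^2$ instead would give a manifold homeomorphic to $B$. So the maps $V\to R\times D^2$ extend by the identity to a map $B'\to B$, which is a homology equivalence by Mayer–Vietoris.

Loops in $B$ can be pushed off each $R\times D^2$, so the map is surjective on $\pi_1$. On the boundary, two sides of the removed square are replaced by one side of $Q_3^\circ$. ∎

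## 4. Fillable blocks

Call a block *periodic* if it is isometric to
$$(S\times\mathbb R)/\big((x,t)\sim(\psi x,t+h)\big),$$
where $h>0$ and $\psi$ is an isometry of finite order of a block $S$ without corners.

**Lemma 4.1.** *For every $m$ and all $u,v>0$, there are an $m$-surface $(\Theta,\tau)$ and a block metric on $E=M(\tau)$ for which $\partial E=\partial\Theta\times S^1$ is the Riemannian product $S^1_u\times S^1_v$. Moreover, $E$ is a union of three periodic blocks glued along boundary tori.*

*Proof.* **The outer pieces.** Let $F\to D^2$ be the cyclic cover with group $\mathbb Z/m=\prod_i\mathbb Z/p_i$, branched over $r$ points, where the loop around the $i$th point maps to a generator of $\mathbb Z/p_i$. The boundary loop maps to a generator of $\mathbb Z/m$, so $F$ has one boundary circle. Also
$$\chi(F)=m\Big(1-\sum_i(1-1/p_i)\Big)<0.$$

Let $\rho$ generate the deck group. The quotient $F/\langle\rho^{p_i}\rangle$ is a cyclic cover of the disc branched at one point, so it is a disc. By transfer, $\rho^{p_i}$ fixes no nonzero vector of $H_1(F;\mathbb Q)$. Thus every eigenvalue of $\rho$ has order in $C(m)$. Since $H_1(F)$ is free abelian, it has type $C(m)$.

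Lift a hyperbolic metric from the quotient orbifold, apply (S1), and rescale so that $\partial F=\mathbb R/\mathbb Z$. Then $\rho$ is an isometry that rotates $\partial F$ by a rational number $\theta$. The mapping tori $M(\rho^{\pm1})$ are periodic blocks. Let $s'$ be arc length on $\partial F$, and put $s=s'\mp\theta t$. In the coordinates $(s,t)\in(\mathbb R/\mathbb Z)^2$, their boundary metrics are
$$(ds\pm\theta\,dt)^2+dt^2.\tag{1}$$

**The middle piece.** Put $c=\sqrt{1+\theta^2}$. Let $P$ be a block pair of pants whose boundary circles $c_+,c_-,c_0$ have lengths $1/c,\ 1/c,\ cu/v$. Parametrize each by $s\in\mathbb R/\mathbb Z$, at constant speed and in the boundary orientation.

Choose a closed 1-form $\alpha$ on $P$ that equals $\pm(\theta/c^2)\,ds$ near $c_\pm$ and vanishes near $c_0$. It exists because the three periods sum to zero. Give $P\times\mathbb R/\mathbb Z$ the metric
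$$g_P+c^2(dt+\alpha)^2.$$
Since $\alpha$ is locally exact, this metric is locally a product of $P$ and a line, so it is a block metric.

This block is periodic. Indeed, the periods of $dt+\alpha$ are rational, so they form a group $\frac1d\mathbb Z$ for some integer $d\geq1$. Integration gives a fibration over $\mathbb R/\frac1d\mathbb Z$. Its fibre is a Riemannian $d$-fold cover of $P$, orthogonal to the $t$-circles. The return map along these circles is an isometry of order $d$.

**Gluing.** The metric on $c_\pm\times\mathbb R/\mathbb Z$ is
$$c^{-2}ds^2+c^2\big(dt\pm\theta c^{-2}ds\big)^2=ds^2\pm2\theta\,ds\,dt+c^2dt^2,$$
which equals (1). Glue $M(\rho^{\pm1})$ to these two tori, and call the result $E$.

The $t$-coordinates agree, so $E$ fibres over the circle with fibre $\Theta=F\cup P\cup F$. The monodromy $\tau$ is the identity on $P$ and is isotopic to $\rho^{\pm1}$ on the two copies of $F$. As $H_1(\Theta)=H_1(F)\oplus H_1(F)$, the pair $(\Theta,\tau)$ is an $m$-surface. Finally, $\partial E=S^1_{cu/v}\times S^1_c$, and we rescale by $v/c$. ∎

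**Lemma 4.2.** *Every closed periodic block $Z$ is fillable, and a filling exists for every $\epsilon>0$.*

*Proof.* Let $Z$ be given by $(S,\psi,h)$, with $\psi$ of order $d$. Then $z^d-1$ annihilates $H_*(S)$, so this module has type $\{e:e\mid d\}$. Choose $m$ coprime to $d$, and take $E$ from Lemma 4.1 with $u=\epsilon$ and $v=h$.

The infinite cyclic cover $\widetilde E\cong\Theta\times\mathbb R$ has boundary $S^1_\epsilon\times\mathbb R$. Its generating deck isometry $\delta$ translates this boundary by $h$. Put
$$V=(S\times\widetilde E)/\langle\psi\times\delta\rangle .$$
This is a block with boundary $Z\times S^1_\epsilon$. Topologically it is $M(\psi\times\tau)$, so Lemma 2.2 gives the required map to $Z\times D^2$. ∎

A homology 3-sphere does not fibre over the circle, so Lemma 4.2 does not apply to it. The next result reduces the filling of a union to the filling of the doubles of its pieces.

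**Proposition 4.3.** *Let $\Sigma=Y_+\cup_TY_-$ be a closed block, glued from two blocks along their common boundary $T$. If each of $Y_\pm$ is a disjoint union of periodic blocks, then $\Sigma$ is fillable.*

*Proof.* **Step 1: an auxiliary three-dimensional block.** Delete one square from the $4\times4$ square torus, and attach a cylinder of four squares to the resulting boundary. By (S2) we obtain a block $G$, a torus with one hole. It contains a horizontal closed geodesic $x_+$ and a vertical closed geodesic $x_-$ that have flat product neighbourhoods and cross once.

Bend $G\times[0,1]$ along the disjoint circles $x_+\times\{1\}$ and $x_-\times\{0\}$. The resulting block $L$ has five facets:

- the side annulus $A_0=\partial G\times[0,1]$;
- two new annuli $A_\pm=x_\pm\times[0,\eta]$, for a small $\eta>0$;
- two pairs of pants $P_\pm$, which are what remains of the top and the bottom.

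Attach 2-handles $D^2\times[0,\eta]$ along $A_+$ and $A_-$, and call the result $\widehat L$. We claim that $\widehat L$ is a 3-ball. Choose disjoint proper arcs $a_\pm$ that cut $G$ into a disc, with $a_\pm$ crossing $x_\pm$ once and missing $x_\mp$. The discs $a_\pm\times[0,1]$ are cocores of the two 1-handles of the handlebody $G\times[0,1]$. Each 2-handle therefore cancels one 1-handle, which proves the claim.

The boundary of $\widehat L$ consists of $A_0$ and two discs $\widehat P_\pm$, obtained by capping two boundary circles of $P_\pm$. By coning, the product structure of $A_0$ extends to a homeomorphism
$$\widehat L\cong D^2\times[0,1]\tag{2}$$
that takes $\widehat P_\pm$ to the two ends.

**Step 2: assembly.** Given a small $\epsilon$, rescale $L$ so that $\partial G$ has length $\epsilon$. Let $h$ and $\eta$ now denote the heights of $A_0$ and $A_\pm$. For small $\epsilon$ we can remove a collar of width $h$ from $Y_+$, and its pieces stay periodic. So we may write
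$$\Sigma=Y_+\cup(T\times[0,h])\cup Y_- .$$
Glue along the facets $T\times P_\pm$ to form the block
$$V_0=(Y_+\times P_+)\cup(T\times L)\cup(Y_-\times P_-).$$
Every corner of the three pieces lies in a glued facet, so $V_0$ has no corners. Its boundary is isometric to
$$(\Sigma\times S^1_\epsilon)\ \sqcup\ (Z_+\times x_+)\ \sqcup\ (Z_-\times x_-),$$
where $Z_\pm=Y_\pm\cup(T\times[0,\eta])\cup Y_\pm$ is the double of $Y_\pm$ with a collar inserted.

**Step 3: filling.** If we attach $Z_\pm\times D^2$ to $V_0$, we obtain
$$(Y_+\times\widehat P_+)\cup(T\times\widehat L)\cup(Y_-\times\widehat P_-).$$
By (2), this is homeomorphic to $\Sigma\times D^2$ relative to the boundary.

The double of a periodic block, with a collar inserted, is periodic: perform the same operation on $(S,\psi)$. So Lemma 4.2 provides fillings $V_\pm$ with boundaries $Z_\pm\times x_\pm$. The block $V=V_0\cup V_+\cup V_-$ has boundary $\Sigma\times S^1_\epsilon$. By Mayer–Vietoris, the maps $V_\pm\to Z_\pm\times D^2$ extend by the identity to a homology equivalence $V\to\Sigma\times D^2$. ∎

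## 5. Proof of Theorem A

A compact acyclic $n$-manifold is orientable. By Lefschetz duality its boundary has the homology of $S^{n-1}$, and by Mayer–Vietoris its double has the homology of $S^n$.

**Proposition 5.1.** *There is an acyclic four-dimensional block $W$ without corners whose boundary is fillable.*

*Proof.* Let $P$ be a block pair of pants with boundary circles $c_0,c_1,c_2$ of length 1. The block $P\times P$ has six facets and nine corners $T_{ij}=c_i\times c_j$.

The group $H_1(P\times P)$ has basis $a_1,a_2,b_1,b_2$, where $a_i=[c_i\times\mathrm{pt}]$ and $b_j=[\mathrm{pt}\times c_j]$. The group $H_2(P\times P)$ has as a basis the four classes $[T_{ij}]$ with $i,j\in\{1,2\}$. There is no higher homology.

Truncate these four corners. Fix any $m$, and take $E$ from Lemma 4.1 with $u=v=1$. Glue a copy of $E\times[0,\epsilon]$ to each new facet $T_{ij}\times[0,\epsilon]$. Use an isometry $\partial E\to T_{ij}$ that takes $\partial\Theta$ to the following circle factor:

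| corner | $T_{11}$ | $T_{21}$ | $T_{22}$ | $T_{12}$ |
|---|---|---|---|---|
| class of $\partial\Theta$ | $a_1$ | $b_1$ | $a_2$ | $b_2$ |

Call the resulting block $W_0$.

By Lemma 2.2 with $S$ a point, $(E,\partial E)\to(D^2\times S^1,S^1\times S^1)$ is a homology equivalence of pairs. So $H_*(W_0,P\times P)$ is $\mathbb Z^4$ in degrees 2 and 3, and zero otherwise. The boundary maps send the generators in degree 2 to $a_1,b_1,a_2,b_2$, and those in degree 3 to the four classes $\pm[T_{ij}]$. Both maps are isomorphisms, so $W_0$ is acyclic.

The corners of $W_0$ are the five tori $T_{ij}$ with $ij=0$. Each is a Riemannian product of two circles, hence periodic, hence fillable. Lemma 3.1 gives an acyclic block $W$ without corners.

The boundary $\Sigma=\partial W$ is glued along tori from eight copies of $E$ and six products of a circle with a pair of pants. Here product collars are absorbed into the six products. Cutting each $E$ into its three pieces decomposes $\Sigma$ into periodic blocks.

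Since $\Sigma$ is a homology sphere, the dual graph of this decomposition is a tree. A proper 2-colouring of the tree gives a decomposition $\Sigma=Y_+\cup Y_-$ to which Proposition 4.3 applies. ∎

**Existence.** Let $B^0$ be a point and let $B^1=[0,1]$. Suppose that $B^n$ is an acyclic $n$-dimensional block without corners. Then $B^n\times W$ is an acyclic block. Its corners are the components of $\partial B^n\times\Sigma$, which are closed and fillable. Lemma 3.1 turns it into an acyclic block $B^{n+4}$ without corners.

This defines $B^n$ for all $n\equiv0,1\pmod4$. The doubles of these blocks are homology spheres in all positive dimensions congruent to $0$ or $1$ modulo 4. The boundaries $\partial B^{4k}$ are homology spheres in all dimensions congruent to $3$ modulo 4. All of them are closed blocks, so they have nonpositive curvature operator.

**Infinitely many examples.** Let the integer $m=p_1\cdots p_r$ in Proposition 5.1 vary, with $r\ge4$. The piece $M(\rho)\subset E$ is Seifert fibred over a disc with cone points of orders $p_1,\dots,p_r$. So $\pi_1\big(M(\rho)/\partial M(\rho)\big)$ surjects onto the cocompact Fuchsian group
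$$\Gamma_m=\langle y_1,\dots,y_r\mid y_i^{p_i}=1,\ y_1\cdots y_r=1\rangle .$$

Project one copy of $M(\rho)\times[0,\epsilon]\subset W_0$ to $M(\rho)/\partial M(\rho)$, and collapse the rest of $W_0$. This shows that $\pi_1W_0$ surjects onto $\Gamma_m$. The same collapse applies to $\Sigma$.

By Lemma 3.1 and induction, $\pi_1B^n$ surjects onto $\Gamma_m$ for $n\ge4$. The double of $B^n$ retracts onto $B^n$. For $k\ge2$, the manifold $\partial B^{4k}\cong\partial(B^{4k-4}\times W)$ retracts onto a copy of $W$. So the fundamental group of each of our examples of dimension at least 3 surjects onto $\Gamma_m$.

The group $\Gamma_m$ has orbifold Euler characteristic $\chi\le2-r/2$. It contains a closed surface group of some finite index $i$, which needs $2-i\chi$ generators. By Schreier's inequality, $\Gamma_m$ needs at least $1-\chi\ge r/2-1$ generators. The ranks of our fundamental groups are therefore unbounded in each of these dimensions.

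**Nonexistence.** This part is classical; see [BK]. Let a closed oriented manifold of dimension $2k$ have nonpositive curvature operator. At each point, diagonalizing the operator gives 2-forms $\omega_a$ such that the curvature forms in an orthonormal frame are
$$\Omega_{ij}=-\sum_a\omega_a(e_i,e_j)\,\omega_a .$$
The Chern–Gauss–Bonnet integrand is then a positive multiple of
$$(-1)^k\sum_{a_1,\dots,a_k}\big(*(\omega_{a_1}\wedge\dots\wedge\omega_{a_k})\big)^2 .$$
For odd $k$ this gives $\chi\le0$, whereas a homology $2k$-sphere has $\chi=2$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Choose pairwise coprime integers $m_2,\dots,m_n$, each a product of two distinct primes. Then $C(m_k)=\{m_k\}$. Put
$$D_k=\Big\{\prod_{i\in I}m_i\ :\ \emptyset\ne I\subseteq\{2,\dots,k\}\Big\}.$$
In particular $D_1=\emptyset$, and a module of type $D_1$ is zero.

Give an $m_k$-surface a block metric by (S1), scale it, and glue it into the hole of $Q_3^\circ$. Extend its homeomorphism by the identity. The result $(\Theta_k,\tau_k)$ is an $m_k$-surface that is also a block with three equal sides and three right angles. The map $\tau_k$ need not be an isometry.

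### The cell

We construct a $k$-dimensional block $U_k$ with facets $\partial_0U_k,\dots,\partial_kU_k$, and a homeomorphism $\phi_k$ of $U_k$. The map $\phi_k$ will preserve every face. On a thin product neighbourhood of a face, it will be the product of its restriction to that face with the identity.

Start with $U_1=[0,1]$ and $\phi_1=\mathrm{id}$. For $k\ge2$, obtain $U_k$ from $U_{k-1}\times[0,1]$ by inserting a small copy of $\Theta_k$ at the corner
$$R=\partial_0U_{k-1}\times\{1\}.$$
Let $\phi_k$ be $(\phi_{k-1}|_R)\times\tau_k$ on $R\times\Theta_k$, and $\phi_{k-1}\times\mathrm{id}$ elsewhere. The two formulas agree along the seam. The product condition persists because $\tau_k$ is the identity near $\partial\Theta_k$.

The insertion merges $\partial_0U_{k-1}\times[0,1]$ and $U_{k-1}\times\{1\}$ into one facet, which we call $\partial_0U_k$. Put $\partial_kU_k=U_{k-1}\times\{0\}$. For $0<j<k$, let $\partial_jU_k$ be the facet obtained from $\partial_jU_{k-1}\times[0,1]$.

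For $J\subseteq\{0,\dots,k\}$, write $U_k^J=\bigcap_{j\in J}\partial_jU_k$, with $U_k^\emptyset=U_k$.

**Lemma 6.1.** *The face $U_k^J$ is empty for $J=\{0,\dots,k\}$. For every other $J$ it is nonempty and connected, its reduced homology has type $D_k$, and the projection $M(\phi_k|_{U_k^J})\to S^1$ is a homology equivalence.*

*Proof.* The last assertion follows from the preceding one, by Lemma 2.1(b) and (W) applied to the map to a point. We prove the rest by induction. The case $k=1$ is clear.

Let $J\subseteq\{1,\dots,k-1\}$, and put $A=U_{k-1}^J$ and $A'=U_{k-1}^{J\cup\{0\}}$. There are equivariant homeomorphisms
$$U_k^{J\cup\{k\}}\cong A,\qquad U_k^{J\cup\{0,k\}}\cong A',\qquad U_k^{J\cup\{0\}}\cong A\cup_{A'}(A'\times[0,1]).$$
The third space deformation retracts equivariantly onto $A$. So the induction hypothesis covers these three faces.

The remaining face $U_k^J$ is $A\times[0,1]$ with $\Theta_k$ inserted at $A'\times\{1\}$. It is nonempty and connected. Collapsing $\Theta_k$ to a disc gives an equivariant map $U_k^J\to A\times[0,1]$. By excision and Lemma 2.2, the relative homology of this map has type $m_k(D_{k-1}\cup\{1\})$. The long exact sequence now shows that $\widetilde H_*(U_k^J)$ has type
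$$D_{k-1}\cup m_k(D_{k-1}\cup\{1\})=D_k .\qquad∎$$

### Gluing the cells

Let $K$ be the barycentric subdivision of a PL triangulation of $X$. Colour each vertex by the dimension of the simplex of which it is the barycentre. Every $n$-simplex of $K$ has one vertex of each colour $0,\dots,n$. The link of every nonempty simplex is a flag PL sphere (empty for an $n$-simplex).

Let $Y$ be a space with closed subspaces $\partial_0Y,\dots,\partial_nY$ that have no common point. Form $K[Y]$ from copies $\{\sigma\}\times Y$, one for each $n$-simplex $\sigma$ of $K$. Identify $(\sigma,y)$ with $(\sigma',y)$ when $\sigma$ and $\sigma'$ have the same vertex of colour $j$ for every $j$ such that $y\notin\partial_jY$.

For the standard simplex $\Delta$, with $\partial_j\Delta$ opposite the vertex $j$, we have $K[\Delta]=X$ and $K[\Delta\times S^1]=X\times S^1$.

Put $X'=K[U_n]$. The map $\phi_n$ induces a homeomorphism $\phi$ of $X'$. Define
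$$N=M(\phi)=K[M(\phi_n)].$$

**$N$ is a closed aspherical manifold.** Let $(\sigma,y)\in X'$, and put $J=\{j:y\in\partial_jU_n\}$. Let $\nu$ be the nonempty face of $\sigma$ whose colours are those outside $J$.

Near $(\sigma,y)$, the space $X'$ is a metric product. One factor is an open subset of the interior of $U_n^J$, which is a nonpositively curved Riemannian manifold. The other is a union of orthants $[0,\infty)^J$, one for each $n$-simplex containing $\nu$. These orthants form the Euclidean cone on the link of $\nu$, with its all-right spherical metric.

The link is a sphere, so $X'$ is a closed topological manifold. The link is flag, so the cone is CAT(0) by the theorems of Gromov and Berestovskii [BH, II.5.18 and II.3.14]. Hence $X'$ is locally CAT(0).

The space $X'$ is connected, because $U_n$ is connected, its facets are nonempty, and any two $n$-simplices of $K$ are joined by a chain of adjacent ones. By the Cartan–Hadamard theorem [BH, II.4.1], $X'$ is aspherical. So its mapping torus $N$ is a closed aspherical $(n+1)$-manifold.

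**The homology equivalence.** Choose any metric on $M(\phi_n)$, and let $d_j$ be the distance to $M(\phi_n|_{\partial_jU_n})$. The functions $d_j/\sum_id_i$ are the barycentric coordinates of a map to $\Delta$. Together with the projection to the circle, they give a map
$$g:M(\phi_n)\to\Delta\times S^1,\qquad g^{-1}(\partial_j\Delta\times S^1)=M(\phi_n|_{\partial_jU_n}).$$
So $g$ induces a map $f:N\to X\times S^1$.

Let $\nu$ be a closed simplex of $K$, and let $J$ be the set of colours it omits. Then $f^{-1}(\nu\times S^1)$ is a copy of $M(\phi_n|_{U_n^J})$. By Lemma 6.1 it maps to $\nu\times S^1$ by an integral homology equivalence, and hence by a homology equivalence with any constant coefficients.

A local system on $X$ is constant on $\nu$. Induction over the subcomplexes of $K$, using Mayer–Vietoris and the five lemma, now shows that $f$ is a homology equivalence for every local system pulled back from $X$. This proves Theorem B. ∎

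## 7. What remains open

Theorem A excludes dimensions $n\equiv2\pmod4$ only under its curvature hypothesis. For arbitrary aspherical manifolds of dimension $n\ge6$, that exclusion is a case of the Hopf–Thurston conjecture and is not proved here. I also do not know whether the circle in Theorem B can be omitted whenever $X$ has odd dimension.
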